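\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arcosh}{arcosh}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{The coarse Baum--Connes conjecture for the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}
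\maketitle

\begin{abstract}
Let $X$ be an algebraic surface over an arbitrary field. We show that every countable group of birational transformations of $X$ has finite decomposition complexity. Such a group therefore has property A, embeds coarsely into Hilbert space, and satisfies the coarse Baum--Connes conjecture.

It follows that the plane Cremona group is exact, and that the Baum--Connes assembly map with coefficients is split injective for each of its countable subgroups. In characteristic zero the same holds for the birational group of every threefold that is not rationally connected. These results extend the theorems of Guentner--Higson--Weinberger and Guentner--Tessera--Yu from linear groups to the birational groups of surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y$ be a discrete metric space with bounded geometry. The coarse Baum--Connes conjecture predicts that the assembly map
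$$\mu:\lim_{d\to\infty}K_*(P_d(Y))\to K_*(C^*(Y)),$$
from the $K$-homology of the Rips complexes to the $K$-theory of the Roe algebra, is bijective. For a group with a finite classifying space it implies the Novikov conjecture. Surjectivity fails for some expanders \cite{HLS}, and a recent preprint gives a space for which injectivity fails \cite{OAI}. One therefore asks which of the groups occurring in geometry satisfy the conjecture.

Yu \cite{Yu} proved it for spaces that embed coarsely into Hilbert space, and introduced property A as a sufficient condition for such an embedding. For groups, property A is equivalent to exactness of the reduced $C^*$-algebra \cite{Oz}. It holds for linear groups \cite{GHW}, mapping class groups \cite{Ham,Kida} and $\mathrm{Out}(F_n)$ \cite{BGH}. Linear groups have the stronger property of \emph{finite decomposition complexity}, or FDC \cite{GTY1}. The Cremona group $\Cr_2(k)=\Bir(\PP^2_k)$ is often compared with these three families. It shares with them a Tits alternative for finitely generated subgroups \cite{Can}. To our knowledge, it was not known whether its finitely generated subgroups are exact, embed coarsely into Hilbert space, or satisfy the coarse Baum--Connes conjecture.

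We answer all three questions at once.

\begin{theorem}\label{thm:main}
Let $X$ be a variety of dimension at most two over a field $k$. Every countable subgroup of $\Bir(X)=\Aut(k(X)/k)$ has finite decomposition complexity. In particular, it satisfies the coarse Baum--Connes conjecture.
\end{theorem}

We call a group \emph{poly-linear} if it has a finite subnormal series in which each factor is finite, abelian, or linear over some field. For countable poly-linear groups, FDC is known from \cite{GTY1,GTY2}. The birational group of a non-rational surface is poly-linear, so the content of Theorem \ref{thm:main} is the Cremona group.

The group $\Cr_2(\mathbb C)$ is not linear \cite{Cor}. It acts on the infinite-dimensional hyperbolic space of Picard and Manin \cite{Man,Can}, and on an infinite-dimensional CAT(0) cube complex found by Lonjou and Urech \cite{LU}. Neither action is proper, and the existence of such actions does not by itself give property A. Indeed, there are non-exact groups acting properly on CAT(0) cube complexes \cite{Osa}, and an extension of two coarsely embeddable groups need not be coarsely embeddable \cite{AT}. Theorem \ref{thm:main} has the following consequence, which also reaches some varieties of higher dimension.

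\begin{corollary}\label{cor:main}
Let $X$ be either
\begin{enumerate}[(1)]
\item a variety of dimension at most two over any field, or
\item a projective variety over an algebraically closed field of characteristic zero whose maximal rationally connected fibration has fibres of dimension at most two, for instance a threefold that is not rationally connected.
\end{enumerate}
Then $\Bir(X)$ is exact. Each of its countable subgroups has FDC, embeds coarsely into Hilbert space, satisfies the coarse Baum--Connes conjecture, and has a split injective Baum--Connes assembly map for every separable coefficient algebra.
\end{corollary}

We do not settle the case of $\Cr_n$ for $n\geq3$. We also make no claim about surjectivity of the equivariant assembly map; note that $\Cr_2(\mathbb C)$ contains $\mathrm{SL}_3(\mathbb Z)$.

The plan of the proof comes from the work of Deng, Wang and Yu on relative expanders \cite{DWY}. They treat an extension in two stages. The geometry of the quotient is used to cut the problem into pieces lying near single fibres, and these pieces are then handled by the separate geometry of the fibres. Here the orbit map to the Picard--Manin space takes the place of the quotient map. The fibres are the sets of transformations having bounded degree with respect to a fixed net or pencil. In \cite{DWY} the cutting is done in twisted Roe algebras, because the quotient is only known to embed into Hilbert space. Our main observation is that the relevant part of the Picard--Manin space has \emph{finite} asymptotic dimension once the cusps belonging to pencils of rational curves are collapsed. So the cutting can be done in the metric space itself, by the fibering theorem of \cite{GTY2}. No twisted algebras are needed, and the conclusion is stronger than a statement in $K$-theory.

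Several ingredients are borrowed. Finite-dimensionality rests on Noether's inequality and on adjoint classes, both classical. We use them through the infinite Weyl group, as in Blanc--Cantat \cite{BC}. A convex subset of the Picard--Manin space close to ours, together with its cusps, was studied by Lonjou \cite{Lon}. The passage from small to large scales by radial projection is the argument used for hyperbolic groups in \cite{Roe}. Treating cusps separately follows the work of Osin \cite{Osin} and Dadarlat--Guentner \cite{DG} on relatively hyperbolic groups.

Section 2 lists the poly-linear groups that we need. Section 3 recalls decomposition complexity and reduces Theorem \ref{thm:main} to the Cremona group of a countable field. In Section 4 we construct the base space and bound its asymptotic dimension. Section 5 deals with the fibres, and Section 6 assembles the proof.

\section{Poly-linear structure of some birational groups}

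This section collects four standard examples. Poly-linearity passes to subgroups, to extensions and to overgroups of finite index.

We first remove the ground field from the discussion. Let $K/F$ be a finitely generated field extension, and let $F'$ be the algebraic closure of $F$ in $K$. Then $F'/F$ is finite, so $\Aut(K/F')$ has finite index in $\Aut(K/F)$. The ring $K\otimes_{F'}\overline F$ has a unique prime ideal. Its residue field $\widetilde K$ contains $K$ and is finitely generated over $\overline F$, of the same transcendence degree as $K/F$. Extension of scalars gives an embedding
\begin{equation}\label{eq:base}
\Aut(K/F')\hookrightarrow\Aut(\widetilde K/\overline F).
\end{equation}

\medskip\noindent{\bf Example 1: curves.}
The automorphism group of a smooth projective curve over an algebraically closed field is $\PGL_2$, virtually abelian, or finite. By \eqref{eq:base}, $\Aut(K/F)$ is poly-linear whenever $K/F$ is finitely generated of transcendence degree at most one.

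\medskip\noindent{\bf Example 2: automorphisms of projective varieties.}
Let $S$ be a projective variety over an algebraically closed field. The group $\Aut(S)$ acts linearly on the finite-dimensional space $N^1(S)$ of numerical divisor classes. The graphs of the elements in the kernel all have the same Hilbert polynomial, so the kernel is the group of points of an algebraic group. By Chevalley's theorem, its identity component is an extension of an abelian variety by a linear group. Thus $\Aut(S)$ is poly-linear.

\medskip\noindent{\bf Example 3: non-rational surfaces.}
Let $X$ be a non-rational surface over an algebraically closed field $k$. If $X$ is not ruled, then $\Bir(X)$ is the automorphism group of its unique minimal model. Otherwise $X$ is birational to $C\times\PP^1$ for a curve $C$ of positive genus, and $\Bir(X)=\PGL_2(k(C))\rtimes\Aut(C)$. In both cases $\Bir(X)$ is poly-linear.

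\medskip\noindent{\bf Example 4: groups preserving a linear system.}
Let $k$ be algebraically closed and $K=k(\PP^2)$. Let $V\subset K$ be a $k$-subspace with $2\le\dim V<\infty$. Suppose that $\Gamma\le\Cr_2(k)$ and that each $g\in\Gamma$ satisfies $g^*V=\phi_gV$ for some $\phi_g\in K^\times$. A function $\phi$ with $\phi V=V$ is algebraic over $k$, hence constant. So $\phi_g$ is unique up to a scalar, and $\Gamma$ acts on $\PP(V)$ by projective transformations. The kernel of this action fixes pointwise the field $F$ generated by the ratios of elements of $V$. Since $K/F$ has transcendence degree at most one, Example 1 shows that $\Gamma$ is poly-linear.

\section{Decomposition complexity and the coarse Baum--Connes conjecture}

We now recall the definition of FDC and the results about it that will be used.

\subsection{Finite decomposition complexity}

A \emph{metric family} is a set of metric spaces. It is \emph{bounded} if the diameters of its members are uniformly bounded. Subsets of a metric space are \emph{$r$-disjoint} if any two points lying in different subsets are more than $r$ apart.

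\begin{definition}[\cite{GTY1,GTY2}]
A metric family $\mathcal X$ is $r$-decomposable over a metric family $\cY$ if each member of $\mathcal X$ is a union of two subsets, each of which is an $r$-disjoint union of members of $\cY$. The families with FDC form the smallest class that contains the bounded families and has the following property: if for every $r$ the family $\mathcal X$ is $r$-decomposable over some family in the class, then $\mathcal X$ is in the class.
\end{definition}

A metric space has \emph{finite asymptotic dimension} if there is an $N$ such that, for every $r$, it is a union of $N$ subsets, each an $r$-disjoint union of uniformly bounded sets. A countable group always carries a proper left-invariant metric $d_G$, whose choice is immaterial.

\begin{theorem}[Guentner--Tessera--Yu \cite{GTY1,GTY2}]\label{thm:GTY}
\leavevmode
\begin{enumerate}[(1)]
\item A metric family that embeds coarsely, with uniform control functions, into a space with FDC has FDC.
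\item A metric space of finite asymptotic dimension has FDC.
\item Let $\varphi:Y\to B$ be a map of metric spaces such that the distance between $\varphi(y)$ and $\varphi(y')$ is bounded in terms of the distance between $y$ and $y'$. Suppose that $B$ has FDC and that, for every $R$, the family of preimages of subsets of diameter less than $R$ has FDC. Then $Y$ has FDC.
\item Countable linear, abelian and finite groups have FDC. Among countable groups, FDC passes to subgroups, extensions and overgroups of finite index.
\item A space with bounded geometry and FDC has property A.
\end{enumerate}
\end{theorem}

By (4), every countable poly-linear group has FDC.

\subsection{Reduction to the Cremona group}

A countable group with property A embeds coarsely into Hilbert space and satisfies the coarse Baum--Connes conjecture \cite{Yu}. It is exact \cite{Oz}, and its Baum--Connes assembly map with coefficients is split injective \cite{HR,Hig}. So it is enough to prove the assertions about FDC.

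By \eqref{eq:base} and Examples 1 and 3, only rational surfaces over algebraically closed fields remain. A countable set of Cremona transformations is defined over a countable algebraically closed subfield. Hence Theorem \ref{thm:main} is a consequence of the next statement.

\begin{theorem}\label{thm:cremona}
If $k$ is a countable algebraically closed field, then the countable group $G=\Cr_2(k)$ has finite decomposition complexity.
\end{theorem}

We keep this $k$ and this $G$ throughout Sections 4 and 5.

\section{The Picard--Manin space}

Here we construct a metric space $(\cH,\delta)$ of finite asymptotic dimension which contains an orbit of $G$. It will be the base of the fibration.

\subsection{Preliminaries}

Let $Z$ be the direct limit of the groups $\Pic(S)$ under pull-back, where $S\to\PP^2$ runs over all finite sequences of point blow-ups. It has a basis consisting of the class $\ell$ of a line and the total exceptional classes $e_p$, one for each proper or infinitely near point $p$. This basis is orthogonal for the intersection form, with $\ell^2=1$ and $e_p^2=-1$. The formula $\omega(z)=-K_S\cdot z$, for $z\in\Pic(S)$, defines a linear form on $Z$. The group $G$ acts on $Z$ and preserves both forms; see \cite{Man,Can,BC}.

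We work in $Z_{\mathbb R}=Z\otimes\mathbb R$, without completing it. A vector is written as a finite sum
$$z=d\ell-\sum_pm_pe_p.$$
Its \emph{degree} is $d=z\cdot\ell$, its \emph{multiplicities} are $m_p=z\cdot e_p$, and $\omega(z)=3d-\sum_p m_p$.

For distinct points $p,q,r$, let $\sigma_{pqr}$ be the reflection $z\mapsto z+(z\cdot\alpha)\alpha$, where $\alpha=\ell-e_p-e_q-e_r$. Let $W$ be the group generated by these reflections and by all permutations of the vectors $e_p$. Each element of $W$ preserves the intersection form, the form $\omega$, and the cone $\{z: z^2\ge0,\ z\cdot\ell>0\}$. It sends all but finitely many $e_p$ to vectors of the form $e_q$. For a finite set $P$ of points, let $W_P$ be generated by the permutations of $P$ and the reflections $\sigma_{pqr}$ with $p,q,r\in P$.

The group $\PGL_3(k)$ acts by permutations, and the standard quadratic involution acts as a reflection composed with a permutation. These generate $G$, by the theorem of Noether and Castelnuovo. So $G$ acts through $W$. Put
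$$\cE=W\cdot e_p,\qquad \cF=\{e+e':\ e,e'\in\cE,\ e\cdot e'=1\}.$$
Both sets are $W$-invariant. Every $e\in\cE$ has $e^2=-1$ and $\omega(e)=1$. The set $\cF$ contains $\ell-e_p=\sigma_{pqr}(e_r)+e_q$.

\begin{lemma}\label{lem:classes}
\leavevmode
\begin{enumerate}[(1)]
\item If $e,e'\in\cE$ are distinct, then $e\cdot\ell\ge0$ and $e\cdot e'\ge0$.
\item If $f\in\cF$, then $f^2=0$, $\omega(f)=2$, $f\cdot\ell>0$, and $f\cdot e\ge0$ for all $e\in\cE$.
\item If $f,f'\in\cF$ are distinct, then $f\cdot f'\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An element of $W$ is a product of finitely many reflections and one permutation. So $e$ and $e'$ lie in $W_P\cdot e_p$ for some finite $P$ containing $p$. By Nagata \cite{Nag}, this orbit consists of classes of irreducible $(-1)$-curves on the blow-up of $\PP^2_{\mathbb C}$ at $|P|$ very general points. Both inequalities follow.

(2) The two equalities are immediate. Write $f=e'+e''$ as in the definition. Then $f\cdot e'=f\cdot e''=0$, and $f\cdot e\geq 0$ for all other $e\in\cE$ by (1). Also $f\cdot\ell\ge0$, and equality is impossible because $\ell^\perp$ is negative definite.

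(3) Two isotropic vectors of positive degree have a positive product unless they are proportional. If they are proportional, they are equal, since $\omega(f)=\omega(f')$.
\end{proof}

The set $\HH=\{c\in Z_{\mathbb R}:c^2=1,\ c\cdot\ell>0\}$ is a real hyperbolic space, with $\cosh\dist(c,\tilde c)=c\cdot\tilde c$. If $\dist(c,\tilde c)=t$, then $\tilde c=(\cosh t)c+(\sinh t)u$ with $u\cdot c=0$ and $u^2=-1$. The Cauchy--Schwarz inequality in $c^\perp$ gives, for $f\in\cF$ and $e\in\cE$,
\begin{align}
\tilde c\cdot f&\le\exp(t)\,c\cdot f,\label{eq:f}\\
|\tilde c\cdot e-c\cdot e|&\le(\cosh t-1)|c\cdot e|+\sinh t\,\sqrt{1+(c\cdot e)^2}.\label{eq:e}
\end{align}
We also use that $(c\cdot z)^2\ge z^2$ for all $c\in\HH$ and $z\in Z_{\mathbb R}$.

\begin{definition}
Let
$$\cH=\{c\in\HH:\ \omega(c)\ge0\text{ and }c\cdot e\ge0\text{ for all }e\in\cE\}.$$
The cusp of $f\in\cF$ is $B_f=\{c\in\cH:c\cdot f<1/2\}$. A point of $\cH$ is thick if it lies in no cusp.
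\end{definition}

The set $\cH$ is convex and $W$-invariant, and it contains $\ell$. Hence it contains $G\ell$.

\begin{lemma}\label{lem:cusps}
Points in different cusps are at distance more than $1/2$.
\end{lemma}

\begin{proof}
Suppose that $c\in B_f$, $\tilde c\in B_{f'}$, $f\ne f'$ and $\dist(c,\tilde c)\le1/2$. Since $(f+f')^2\ge2$, inequality \eqref{eq:f} gives
$$\sqrt2\le c\cdot(f+f')<\tfrac12+\tfrac12\exp(1/2)<\sqrt2,$$
which is absurd.
\end{proof}

\subsection{Decomposition at a small scale}

Call $z\in Z_{\mathbb R}$ \emph{reduced} if its multiplicities are non-negative and, when listed as $m_1\ge m_2\ge\cdots$, satisfy $d\ge m_1+m_2+m_3$. The following is a form of Noether's inequality.

\begin{lemma}\label{lem:noether}
If $z$ is reduced and $\omega(z)\ge0$, then $z^2\ge0$ and $3z^2\ge(d-m_1)\,\omega(z)$.
\end{lemma}

\begin{proof}
Put $\nu=\max\{m_3,(d-m_1)/3\}$. It suffices to prove $z^2\ge\nu\,\omega(z)$. Since $0\le m_i\le\nu$ for $i\ge3$,
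$$z^2-\nu\,\omega(z)=d(d-3\nu)-\sum_im_i(m_i-\nu)\ge d(d-3\nu)-m_1(m_1-\nu)-m_2(m_2-\nu).$$
If $\nu=m_3$, the right side is non-negative, because $d-3\nu\ge(m_1-\nu)+(m_2-\nu)$ and $d\ge m_1\ge m_2\ge\nu$. If $\nu=(d-m_1)/3$, it equals $m_1(d-m_1)-m_2^2+\nu(m_1+m_2)$. This is non-negative because $m_1\ge m_2$ and $d-m_1\ge m_2$.
\end{proof}

For $c\in\cH$ and $s>0$, put $E(c,s)=\{e\in\cE:c\cdot e<s\}$. The next lemma says that a thick point is close to a hyperbolic subspace of bounded dimension, namely the one orthogonal to $E(c,s)$.

\begin{lemma}\label{lem:thick}
Let $c$ be thick, let $1/24\le s\le1/12$, and put $E=E(c,s)$.
\begin{enumerate}[(1)]
\item The members of $E$ are pairwise orthogonal, and only finitely many of them have $c\cdot e\ne0$.
\item We have $\sum_{e\in E}c\cdot e\le12$.
\item The orthogonal projection $c'=c+\sum_{e\in E}(c\cdot e)e$ of $c$ to $E^\perp$ satisfies $1\le (c')^2\le2$.
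\item The space $E^\perp\subset Z_{\mathbb R}$ has dimension at most $1162$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $e,e'\in E$ be distinct, so that $0\le c\cdot(e+e')<1/6$. If $e\cdot e'=1$, then $e+e'\in\cF$, which contradicts thickness. If $e\cdot e'\ge2$, then $(e+e')^2\ge2$, so $c\cdot(e+e')\ge\sqrt2$, again a contradiction. Hence $e\cdot e'=0$ by Lemma \ref{lem:classes}.

The set $E$ contains every $e_p$ with $c\cdot e_p=0$, and this includes all but finitely many $p$. Its other members are orthogonal to these vectors, so they lie in a finite-dimensional subspace. They are linearly independent, so there are finitely many of them.

(2) and (3). Put $M=\sum_{e\in E}c\cdot e$. Then
\begin{equation}\label{eq:cprime}
1\le (c')^2=1+\sum_{e\in E}(c\cdot e)^2\le1+\frac M{12},\qquad \omega(c')=\omega(c)+M\ge M.
\end{equation}
By Lemma \ref{lem:classes}, the vector $c'$ has positive degree, and
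\begin{equation}\label{eq:values}
c'\cdot e=0\ \ (e\in E),\qquad c'\cdot e\ge s\ \ (e\in\cE\setminus E),\qquad c'\cdot f\ge\tfrac12\ \ (f\in\cF).
\end{equation}

Choose a finite set $P$ with at least three points which contains every $p$ with $c'\cdot e_p\neq0$. For $w\in W_P$, the degree of $wc'$ is $c'\cdot w^{-1}\ell$. The vectors $w^{-1}\ell$ are lattice points of a finite-dimensional hyperboloid, on which the function $x\mapsto c'\cdot x$ is positive and proper. So we may choose $w\in W_P$ for which $z=wc'$ has minimal degree.

The multiplicities $c'\cdot w^{-1}e_p$ of $z$ are non-negative by \eqref{eq:values}. For $p,q,r\in P$ the vector $\sigma_{pqr}z$ has degree $2d-m_p-m_q-m_r$, which is at least $d$ by minimality. Thus $z$ is reduced. Label the points so that $m_1\ge m_2\ge\cdots$. As $\ell-e_1\in\cF$, we have $d-m_1\ge1/2$ by \eqref{eq:values}. Lemma \ref{lem:noether} and \eqref{eq:cprime} now give
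$$\frac M2\le3\Big(1+\frac M{12}\Big).$$
Hence $M\le12$ and $(c')^2\le2$.

(4) Let $n$ be the number of non-zero multiplicities of $z$. By \eqref{eq:values}, each of them is at least $1/24$, and $w^{-1}e_p\in E$ whenever $m_p=0$. So $wE^\perp$ lies in the span of $\ell,e_1,\dots,e_n$, and it suffices to show $n\le1161$. Assume $n\ge9$ and consider the adjoint class
$$a=24z-3\ell+e_1+\dots+e_n.$$
It has degree $24d-3$ and multiplicities $24m_i-1\ge0$ for $i\le n$, the others being zero. So it is reduced. Moreover $\omega(a)=24\,\omega(z)-9+n\ge0$. By Lemma \ref{lem:noether},
$$0\le a^2=576\,z^2-48\,\omega(z)+9-n\le1161-n.\qedhere$$
\end{proof}

From now on, put $\kappa=1/(24\cdot289)$ and $\eta=\kappa/4$.

\begin{proposition}\label{prop:small}
There is a partition of $\cH$ into pieces, and a colouring of the pieces by finitely many colours, such that:
\begin{enumerate}[(1)]
\item the pieces of each colour are $\eta$-disjoint;
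\item every non-empty cusp is a piece, and all other pieces have diameter at most $4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give all cusps one colour. They are $\eta$-disjoint by Lemma \ref{lem:cusps}. It remains to partition the thick points.

Put $s_i=1/24+i\kappa$ for $0\le i\le288$. The $289$ intervals $[s_i,s_i+\kappa)$ partition $[1/24,1/12)$. Let $c$ be thick. By Lemma \ref{lem:thick}(2) with $s=1/12$, at most $288$ classes $e\in\cE$ have $c\cdot e\in[1/24,1/12)$. So one of the intervals contains no value $c\cdot e$. Let $i(c)$ be the least index of such an interval, and put $E(c)=E(c,s_{i(c)})$.

Suppose that $c$ and $\tilde c$ are thick, $i(c)=i(\tilde c)=i$, and $\dist(c,\tilde c)\le\eta$. If $e\in E(c)$, then \eqref{eq:e} gives $\tilde c\cdot e<c\cdot e+2\eta<s_i+\kappa$. By the choice of $i$, this forces $\tilde c\cdot e<s_i$. By symmetry,
\begin{equation}\label{eq:same}
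E(c)=E(\tilde c).
\end{equation}

For each set $E$ of the form $E(c)$, the space $\HH_E=\HH\cap E^\perp$ is a hyperbolic space of dimension at most $1161$, by Lemma \ref{lem:thick}(3) and (4). Fix an isometric embedding of it into the real hyperbolic space $\HH^{1161}$. The nearest point projection $\HH\to\HH_E$ is $1$-Lipschitz. If $E(c)=E$, it sends $c$ to $c'/\sqrt{(c')^2}$. This point is at distance at most $\arcosh\sqrt2<1$ from $c$, because $c\cdot c'=(c')^2\le2$. Let $\theta(c)$ be its image in $\HH^{1161}$.

Choose a maximal $1$-separated subset of $\HH^{1161}$. Assigning to each point a nearest point of this subset partitions $\HH^{1161}$ into cells of diameter at most $2$. By comparing volumes, each cell is within distance $1$ of a uniformly bounded number of cells. So the cells can be coloured by finitely many colours in such a way that those of each colour are $1$-disjoint.

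Put two thick points in the same piece if they have the same $i(c)$, the same $E(c)$, and the same cell containing $\theta(c)$. Such a piece has diameter at most $1+2+1$. Its colour is the pair formed by $i(c)$ and the colour of the cell. If two points of the same colour are within distance $\eta$, they have the same set $E$ by \eqref{eq:same}. Their images under $\theta$ are then within distance $\eta<1$, so they lie in the same cell.
\end{proof}

\subsection{Decomposition at large scales}

Write $\rho(c)=\dist(\ell,c)$. For $0\le t\le\rho(c)$, let $\pi_t(c)$ be the point of the segment $[\ell,c]$ at distance $t$ from $\ell$. If $c\in\cH$, then $\pi_t(c)\in\cH$. We collapse the intersection of each cusp with each sphere about $\ell$, as follows.

\begin{definition}
A chain is a finite sequence of points of $\cH$, in which each step from a point $a$ to the next point $b$ is declared either ordinary or a jump. An ordinary step costs $\dist(a,b)$. A jump costs $1$, and is allowed only if $\rho(a)=\rho(b)$ and $a,b$ lie in a common cusp. Let $\delta(c,\tilde c)$ be the infimum of the total costs of chains from $c$ to $\tilde c$.
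\end{definition}

We have $\min\{1,\dist\}\le\delta\le\dist$, so $\delta$ is a metric. Also $|\rho(c)-\rho(\tilde c)|\le\delta(c,\tilde c)$. The metric $\delta$ need not be $G$-invariant.

\begin{lemma}\label{lem:contract}
For every $R\ge1$ there is an $L>R$ with the following property. If $\delta(c,\tilde c)<R$ and $0\le t\le\rho(c)-L$, then $\pi_t(c)$ and $\pi_t(\tilde c)$ either satisfy $\dist(\pi_t(c),\pi_t(\tilde c))\le\eta$ or lie in a common cusp.
\end{lemma}

\begin{proof}
Choose $L>R$ so large that $\epsilon=\exp(R-L)$ is at most $1/6$, and that both $\arcosh(1+\epsilon^2\cosh R)$ and $2\arcosh(1+\epsilon)$ are at most $\eta/(2R+1)$.

Take a chain from $c$ to $\tilde c$ of cost less than $R$. After merging consecutive ordinary steps, it has at most $2R+1$ steps. Every point $a$ of the chain has $\rho(a)\ge t+L-R$, and therefore
\begin{equation}\label{eq:sinh}
\sinh t\le\epsilon\sinh\rho(a).
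\end{equation}
Write $a=(\cosh\rho(a))\ell+(\sinh\rho(a))u_a$, with $u_a$ a unit vector of the Euclidean space $\ell^\perp$ (the sign of the form being reversed).

Consider an ordinary step from $a$ to $b$, and let $\vartheta$ be the angle between $u_a$ and $u_b$. Then
$$\cosh R\ge a\cdot b=\cosh(\rho(a)-\rho(b))+(1-\cos\vartheta)\sinh\rho(a)\sinh\rho(b).$$
By \eqref{eq:sinh},
$$\pi_t(a)\cdot\pi_t(b)=1+(1-\cos\vartheta)\sinh^2t\le1+\epsilon^2\cosh R.$$

Consider next a jump in the cusp $B_f$. Write $f=n(\ell+v)$, with $n>0$ and $v$ a unit vector of $\ell^\perp$. Let $a$ be either endpoint of the jump, and let $\vartheta$ be the angle between $u_a$ and $v$. Then
$$\tfrac12>a\cdot f=n\exp(-\rho(a))+n(1-\cos\vartheta)\sinh\rho(a),$$
so $n(1-\cos\vartheta)\sinh t\le\epsilon/2$ by \eqref{eq:sinh}. There are two cases, which depend only on $f$ and $t$.
\begin{itemize}
\item If $n\exp(-t)\le1/4$, then $\pi_t(a)\cdot f\le1/4+\epsilon/2\le1/3$.
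\item If $n\exp(-t)>1/4$, then $\sinh t<2n$, so $(1-\cos\vartheta)\sinh^2t\le\epsilon$. Thus $\pi_t(a)$ is within $\arcosh(1+\epsilon)$ of the point $(\cosh t)\ell+(\sinh t)v$ of $\HH$.
\end{itemize}

We conclude that each step of the projected chain is \emph{short}, meaning of length at most $\eta/(2R+1)$, or \emph{deep}, meaning that both endpoints have product at most $1/3$ with some $f\in\cF$. If all steps are short, the first alternative of the lemma holds. Otherwise, any run of short steps has total length at most $\eta$. By Lemma \ref{lem:cusps}, all deep steps then belong to the same $f$. By \eqref{eq:f}, both ends of the projected chain have product at most $\exp(\eta)/3<1/2$ with $f$. So they lie in $B_f$.
\end{proof}

\begin{proposition}\label{prop:base}
The metric space $(\cH,\delta)$ has finite asymptotic dimension.
\end{proposition}

\begin{proof}
Let $R\ge1$, and take $L$ from Lemma \ref{lem:contract}. For $c\in\cH$, put $j(c)=\lfloor\rho(c)/L\rfloor$. Let $\pi(c)=\pi_{(j(c)-1)L}(c)$ if $j(c)\ge1$, and $\pi(c)=\ell$ if $j(c)=0$. Then $\dist(c,\pi(c))\le2L$.

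Partition $\cH$ according to the integer $j(c)$ and the piece of Proposition \ref{prop:small} that contains $\pi(c)$. Colour each part by the parity of $j(c)$ and the colour of that piece. The number of colours does not depend on $R$.

If $c$ and $\tilde c$ lie in one part, then $\pi(c)$ and $\pi(\tilde c)$ are either within distance $4$ or joined by a jump. So the parts have $\delta$-diameter at most $4L+4$.

Now suppose that $c$ and $\tilde c$ have the same colour and $\delta(c,\tilde c)<R$. Then $|\rho(c)-\rho(\tilde c)|<L$, so equality of parities gives $j(c)=j(\tilde c)$. If this integer is $0$, then $\pi(c)=\pi(\tilde c)$. Otherwise Lemma \ref{lem:contract} shows that $\pi(c)$ and $\pi(\tilde c)$ are within distance $\eta$ or lie in a common cusp. In every case they lie in the same piece. Hence different parts of the same colour are at $\delta$-distance at least $R$.
\end{proof}

\section{The fibres of the orbit map}

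Let $\varphi:G\to(\cH,\delta)$ be the orbit map $\varphi(g)=g\ell$. The aim of this section is the following result.

\begin{proposition}\label{prop:fibres}
For every $R\ge1$, the family of preimages under $\varphi$ of sets of $\delta$-diameter less than $R$ has FDC.
\end{proposition}

To describe these preimages, put
$$\cM=\{x\in Z:\ x\cdot\ell>0,\ x^2\ge0,\ \omega(x)\ge2,\ x\cdot e\ge0\text{ for all }e\in\cE\}.$$
This set is $W$-invariant. By Lemma \ref{lem:classes}, it contains $G\ell$ and $\cF$. For $x\in\cM$ and $C\ge1$, let
$$Y(x,C)=\{g\in G:\ g\ell\cdot x\le C\}.$$

\begin{proposition}\label{prop:degree}
For every $C\geq1$, the family of all subsets of the sets $Y(x,C)$, $x\in\cM$, has FDC.
\end{proposition}

We postpone its proof and first deduce Proposition \ref{prop:fibres}.

\begin{proof}[Proof of Proposition \ref{prop:fibres}]
Take $L$ from Lemma \ref{lem:contract} and put $C=\exp(2L+R+1)$. Let $Y\subset G$ be such that $\varphi(Y)$ has $\delta$-diameter less than $R$, and let $g_0\in Y$. It suffices to find $x\in\cM$ with $Y\subset Y(x,C)$.

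If $\rho(g_0\ell)\le L$, then $\rho(g\ell)\le L+R$ for all $g\in Y$, and we take $x=\ell$. Otherwise put $t=\rho(g_0\ell)-L$. For $g\in Y$ we have $\dist(g\ell,\pi_t(g\ell))\le L+R$. We apply Lemma \ref{lem:contract} to $g_0\ell$ and $g\ell$.

If $\pi_t(g_0\ell)$ is thick, then $\pi_t(g\ell)$ is within distance $\eta$ of it. So $\dist(g\ell,g_0\ell)\le2L+R+\eta$, and we take $x=g_0\ell$.

If $\pi_t(g_0\ell)$ lies in a cusp $B_f$, then this cusp is unique by Lemma \ref{lem:cusps}. The point $\pi_t(g\ell)$ lies in $B_f$ or within distance $\eta$ of it. By \eqref{eq:f}, $\pi_t(g\ell)\cdot f\le1$ and $g\ell\cdot f\le\exp(L+R)$. We take $x=f$.
\end{proof}

The proof of Proposition \ref{prop:degree} cuts the sets $Y(x,C)$ into pieces lying near cosets of stabilizers. We begin with the stabilizers.

\begin{lemma}\label{lem:stab}
For every $y\in\cM$, the stabilizer $G_y$ is poly-linear.
\end{lemma}

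\begin{proof}
Choose a blow-up $S\to\PP^2$ on which $y$ is the class of a divisor $D$. The class $K_S-D$ has negative degree, so it is not effective. By the Riemann--Roch theorem, the space $V=H^0(S,\mathcal O_S(D))\subset k(\PP^2)$ has dimension at least
$$1+\tfrac12\big(y^2+\omega(y)\big)\ge2.$$
Let $g\in G_y$. Choose a smooth projective surface $S'$ and birational morphisms $\beta,\beta':S'\to S$ with $\beta'=g\circ\beta$. The equality $gy=y$ says that $\beta^*D$ and $(\beta')^*D$ are linearly equivalent. Their spaces of sections are $V$ and $g^*V$, respectively. Hence $g^*V=\phi_gV$ for a rational function $\phi_g$, and Example 4 applies.
\end{proof}

For $x\in\cM$ and a finite set $A\subset\cE$ of pairwise orthogonal classes, put
$$x_A=x+\sum_{e\in A}(x\cdot e)e.$$
This is the orthogonal projection of $x$ to $A^\perp$. Its degree, its square and its value under $\omega$ are at least those of $x$. Its product with every member of $\cE$ is non-negative by Lemma \ref{lem:classes}. So $x_A\in\cM$.

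\begin{proof}[Proof of Proposition \ref{prop:degree}]
Fix $C$. Let $m\ge0$ be an integer and $\Phi\subset\cM$ a finite set. Let $\cY(m,\Phi)$ be the family of all $Y\subset G$ with the following property. There are $x\in\cM$ with $Y\subset Y(x,C)$ and, for each $g\in Y$, a set $A(g)$ such that
\begin{equation}\label{eq:assign}
A(g)\subset\{ge_p:\ x\cdot ge_p>0\},\qquad |A(g)|\le m,\qquad g^{-1}x_{A(g)}\in\Phi.
\end{equation}

If $g\in Y(x,C)$, then $g^{-1}x=d\ell-\sum m_pe_p$ is an integral class with $1\le d\le C$, with $0\le m_p\le d$, and with $\sum m_p\le3d$. If $A(g)$ is the set of all $ge_p$ with $m_p>0$, then $|A(g)|\le3C$ and $g^{-1}x_{A(g)}=d\ell$. So the family in the proposition is contained in $\cY(\lfloor3C\rfloor,\{\ell,2\ell,\dots,\lfloor C\rfloor\ell\})$. We prove by induction on $m$ that $\cY(m,\Phi)$ has FDC for every finite $\Phi$.

\medskip\noindent\emph{The case $m=0$.}
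Here $g^{-1}x\in\Phi$ for all $g\in Y$. Choose $g_0\in Y$ and put $y=g_0^{-1}x\in\Phi$. The isometric copy $g_0^{-1}Y$ of $Y$ lies in $\{g:g^{-1}y\in\Phi\}$. This set is a finite union of right cosets of $G_y$, so it lies in a bounded neighbourhood of $G_y$. As $\Phi$ is finite, the family $\cY(0,\Phi)$ embeds coarsely, with uniform control, into the group $\prod_{y\in\Phi}G_y$. That group has FDC by Lemma \ref{lem:stab}. Now apply Theorem \ref{thm:GTY}(1).

\medskip\noindent\emph{The inductive step.}
Let $m\ge1$ and $r>0$. Let $U\subset G$ be the closed ball of radius $r$ about the identity; it is finite. Let $P$ be the set of points $p$ such that, for some $u\in U$, one of the following holds:
\begin{itemize}
\item $ue_p$ is not of the form $e_q$;
\item $ue_p=e_q$, and $y\cdot e_q\ne0$ for some $y\in\Phi$.
\end{itemize}
The set $P$ is finite. Hence so is
$$\Phi'=\Phi\cup\Big(\cM\cap\{y-je_p:\ y\in\Phi,\ p\in P,\ j\in\mathbb Z,\ 1\le j\le C\}\Big).$$
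We claim that $\cY(m,\Phi)$ is $r$-decomposable over $\cY(m-1,\Phi')$.

Let $Y\in\cY(m,\Phi)$, with $x$ and $A(g)$ as in \eqref{eq:assign}. Let $Y_0$ be the set of $g\in Y$ such that $|A(g)|=m$ and $A(g)\subset A(h)$ for all $h\in Y$ with $d_G(g,h)\le r$. Put $Y_1=Y\setminus Y_0$.

If $g,h\in Y_0$ and $d_G(g,h)\le r$, then $A(g)=A(h)$. So the level sets of $g\mapsto A(g)$ on $Y_0$ are $r$-disjoint. On the level set with value $A$ we have $g^{-1}x_A\in\Phi$. We also have $g\ell\cdot x_A=g\ell\cdot x\le C$, because $A$ is orthogonal to $g\ell$. Using $x_A$ in place of $x$, we see that this level set belongs to $\cY(0,\Phi)\subset\cY(m-1,\Phi')$.

It remains to show $Y_1\in\cY(m-1,\Phi')$. If $g\in Y_1$ and $|A(g)|<m$, keep the set $A(g)$. If $|A(g)|=m$, there are $h\in Y$ with $u=h^{-1}g\in U$ and a class $e=ge_p\in A(g)\setminus A(h)$. We check that $p\in P$. This is clear unless $ue_p=e_q$ for some $q$. In that case $e=he_q$ is orthogonal to every member of $A(h)$, so
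$$\big(h^{-1}x_{A(h)}\big)\cdot e_q=x_{A(h)}\cdot e=x\cdot e>0.$$
Since $h^{-1}x_{A(h)}\in\Phi$, we get $p\in P$ in this case too. Replace $A(g)$ by $A'(g)=A(g)\setminus\{e\}$. It has $m-1$ elements. As $1\le x\cdot e\le C$,
$$g^{-1}x_{A'(g)}=g^{-1}x_{A(g)}-(x\cdot e)e_p\in\Phi'.$$
This proves the claim.

The family $\cY(m-1,\Phi')$ has FDC by the inductive hypothesis. Since $r$ was arbitrary, $\cY(m,\Phi)$ has FDC.
\end{proof}

\section{Proof of the main theorem}

We now combine the base and the fibres, and then derive the corollary.

\begin{proof}[Proof of Theorem \ref{thm:cremona}]
For $g,h\in G$ we have
$$\delta(g\ell,h\ell)\le\dist(g\ell,h\ell)=\rho(g^{-1}h\ell).$$
Balls in $G$ are finite, so the right side is bounded in terms of $d_G(g,h)$. The space $(\cH,\delta)$ has FDC by Proposition \ref{prop:base} and Theorem \ref{thm:GTY}(2). By Proposition \ref{prop:fibres}, the orbit map satisfies the remaining hypothesis of Theorem \ref{thm:GTY}(3). Hence $G$ has FDC.
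\end{proof}

By Section 3.2, this also proves Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:main}]
A discrete group is exact if all its countable subgroups are. By Section 3.2 and Theorem \ref{thm:main}, it remains to prove FDC for countable subgroups in case (2).

Let $X\dashrightarrow B$ be the maximal rationally connected fibration. It is preserved by every birational transformation, which gives an exact sequence
$$1\to\Aut(k(X)/k(B))\to\Bir(X)\to\Bir(B).$$
Countable subgroups of the kernel have FDC, by Theorem \ref{thm:main} applied to the generic fibre.

The variety $B$ is not uniruled \cite{GHS}. By \cite[Section 4]{PS}, we may take it to be projective and $\mathbb Q$-factorial with terminal singularities, and such that all its birational self-maps are isomorphisms in codimension one. Then $\Bir(B)$ acts linearly on $N^1(B)$. An element of the kernel takes an ample divisor to an ample divisor, so it is an automorphism. By Example 2, $\Bir(B)$ is poly-linear. The result follows from Theorem \ref{thm:GTY}(4).
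\end{proof}

\end{document}
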